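\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{caveat}[thm]{Caveat}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hl}{H^{\ell^1}}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sgn}{sgn}

\title[Simplicial volume and normal subgroups]{Simplicial volume and elementary amenable normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57N65; Secondary 20J05, 55N35}

\begin{document}

\begin{abstract}
L\"uck asked whether a closed aspherical manifold has simplicial volume zero if its fundamental group has a non-trivial amenable normal subgroup. We show that the answer is yes for all elementary amenable normal subgroups, and so in particular for manifolds with non-trivial centre. In fact, the fundamental class vanishes in $\ell^1$-homology.

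L\"oh's translation principle reduces this to a bound on the dimension of a quotient group, whose finiteness previously had to be assumed. We prove that the deck group of a regular covering of a finite complex has finite rational cohomological dimension whenever the covering space has finite-dimensional real homology.

As a second application, we show that groups of type~$FP$, including the fundamental groups of closed aspherical manifolds, have finitely generated centre.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Amenable normal subgroups force many invariants of a closed aspherical manifold to vanish. For the $L^2$-Betti numbers and the Euler characteristic this is a theorem of Cheeger and Gromov~\cite{cg}. For the simplicial volume, the known arguments need additional structure, such as a circle action~\cite{vbc,yano} or a fibration over a manifold of smaller dimension. Such structure need not exist: Cappell, Weinberger, and Yan constructed closed aspherical manifolds with non-trivial centre that admit no circle action~\cite{cwy}.

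L\"uck asked whether the algebraic condition alone suffices~\cite[Chapter~14]{lueck}; see also~\cite{bcl}. Does an oriented, closed, aspherical manifold~$M$ satisfy $\|M\|=0$ whenever $\Gamma=\pi_1(M)$ has a non-trivial amenable normal subgroup~$A$? To our knowledge, this has been open even for central subgroups $A\cong\Z$.

The natural setting for the question is $\ell^1$-homology. L\"oh's translation principle turns Gromov's mapping theorem into an isomorphism $\Hl_*(M)\cong\Hl_*(\Gamma/A)$~\cite{loeh}. Hence the fundamental class vanishes in $\ell^1$-homology once the dimension of~$\Gamma/A$ is smaller than that of~$M$. The obstacle is that $\Gamma/A$ might have \emph{infinite} dimension. For central $A\cong\Z$, for instance, the Gysin sequence only says that the homology of~$\Gamma/A$ is eventually periodic. In Section~\ref{sec:dim}, we remove this obstacle:

\begin{thm}[Dimension principle]\label{thm:dim}
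Let $X$ be a finite connected CW-complex, and let $\widehat X\to X$ be a connected regular covering with deck group~$G$. Suppose that $H_*(\widehat X;\R)$ is finite-dimensional, and let $q$ be the largest degree in which it is non-zero. Then
\[ \cd_\Q G\le\dim X-q. \]
For such a covering of an oriented, closed, connected $n$-manifold, $\cd_\Q G=n-q$.
\end{thm}

Together with the translation principle, this answers L\"uck's question for elementary amenable subgroups, and for some others:

\begin{thm}[Vanishing theorem]\label{thm:van}
Let $M$ be an oriented, closed, connected, aspherical manifold, and let $A$ be a non-trivial normal subgroup of~$\pi_1(M)$. Assume one of the following:
\begin{enumerate}
\item The group $A$ is elementary amenable (e.g., central, Abelian, or solvable).
\item The group $A$ is amenable and has a finite classifying space.
\item The group $A$ is amenable and $1<\dim H_*(A;\R)<\infty$.
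\end{enumerate}
Then the fundamental class of~$M$ is zero in $\ell^1$-homology. In particular, $\|M\|=0$.
\end{thm}

We do not settle the question for arbitrary amenable subgroups (Caveat~\ref{cav:amenable}). However, a remaining case would involve a torsion-free amenable group of finite cohomological dimension that is not elementary amenable, and we know of no such group.

The dimension principle also has consequences that do not involve norms:

\begin{cor}[Quotients and centres]\label{cor:intro}\hfil
\begin{enumerate}
\item If $\Gamma$ and its normal subgroup~$N$ are of type~$FP$, then $\cd_\Q(\Gamma/N)<\infty$ (Corollary~\ref{cor:quot}).
\item Every group of type~$FP$ has finitely generated centre. In particular, this holds for fundamental groups of closed aspherical manifolds (Corollary~\ref{cor:centre}).
\item A group acting freely, properly, and cocompactly on $S^k\times\R^l$, with $k\geq1$, has rational cohomological dimension at most~$l$ (Corollary~\ref{cor:sphere}).
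\end{enumerate}
\end{cor}

The second statement answers a question from the work of Conner and Raymond on torus actions on aspherical manifolds; see~\cite{lr,cwy} for the background.

The closest earlier result is due to Bucher, Connell, and Lafont~\cite{bcl}. They answered a special case of L\"uck's question under the hypothesis that the quotient has finite real cohomological dimension, and verified this hypothesis for certain affine manifolds. Finite dimension of the quotient is likewise a hypothesis in Fel'dman's dimension formula for group extensions~\cite[Section~5]{bieri}. Kropholler established finiteness for groups of type~$FP_\infty$ in his class of hierarchically decomposable groups~\cite{kropholler}. Theorem~\ref{thm:dim} imposes no condition on the group.

Our proof first constructs a free resolution whose differentials have the same finite support in all degrees. The homology of the group is then carried by simplices whose vertices form a path in the Cayley graph, and we show that long paths can be collapsed. This second step borrows several ideas. That cycles of very small volume are inessential goes back to Gromov~\cite{vbc,filling}, and was developed by Guth~\cite{guth} and Papasoglu~\cite{papasoglu}. We recall its application to chains carried by long paths from OpenAI's work on the Bass trace conjecture~\cite{openai}; we were unable to consult that text, and we assume nothing from it. We implement the collapse with the random shifts of Miller, Peng, and Xu~\cite{mpx} and the resampling method of Moser and Tardos~\cite{mt}.

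\subsection*{Organisation of this article}
Section~\ref{sec:l1} recalls the translation principle and reduces the vanishing problem to a dimension bound. Resolutions of bounded propagation are constructed in Section~\ref{sec:res}. Section~\ref{sec:paths} deals with the collapse of long paths. These two ingredients give the dimension principle in Section~\ref{sec:dim}. The applications follow in Section~\ref{sec:app}.

\section{$\ell^1$-Homology and amenable quotient maps}\label{sec:l1}

\noindent
We fix notation and state the results on $\ell^1$-homology that we use.

\subsection{$\ell^1$-Invisibility}

The $\ell^1$-homology~$\Hl_*(X)$ of a space~$X$ is the homology of the $\ell^1$-completion of its real singular chain complex. Completing the bar resolution instead defines $\Hl_*(\Gamma;V)$ for a group~$\Gamma$ and a Banach $\Gamma$-module~$V$. There are natural comparison maps
\[ H_*(X;\R)\longrightarrow\Hl_*(X),\qquad H_*(\Gamma;V)\longrightarrow\Hl_*(\Gamma;V). \]
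The first of them preserves the $\ell^1$-semi-norm~\cite[Section~3.1]{loeh}.

\begin{defi}[$\ell^1$-Invisibility~\cite{loeh}]
An oriented closed manifold is \emph{$\ell^1$-invisible} if the comparison map sends its fundamental class to zero.
\end{defi}

The simplicial volume~$\|M\|$ is the $\ell^1$-semi-norm of the fundamental class. It is therefore zero for $\ell^1$-invisible manifolds.

\subsection{Reduction to a dimension bound}

For a field~$k$, let $\cd_kG$ be the projective dimension of the trivial $kG$-module~$k$. We have $\cd_\R G=\cd_\Q G$. Extension of scalars gives one inequality. For the other, note that projective $\R G$-modules are projective over~$\Q G$ and that $\Q$ is a direct summand of~$\R$.

\begin{thm}[Translation principle~{\cite[Theorem~1.1]{loeh}}]
A morphism of Banach chain complexes induces an isomorphism on homology in all degrees if and only if its dual induces an isomorphism on cohomology in all degrees.
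\end{thm}

\begin{prop}\label{prop:reduction}
Let $\Gamma$ be a countable group, let $A$ be an amenable normal subgroup, and let $i>\cd_\R(\Gamma/A)$.
\begin{enumerate}
\item If $X$ is a connected countable CW-complex with fundamental group~$\Gamma$, then $H_i(X;\R)\to\Hl_i(X)$ is zero.
\item For every Banach $\Gamma$-module~$V$, the map $H_i(\Gamma;V)\to\Hl_i(\Gamma;V)$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Put $G=\Gamma/A$, and let $f\colon X\to BG$ induce the projection on fundamental groups, with $BG$ countable. By Gromov's mapping theorem~\cite{vbc,ivanov}, the map~$f$ induces an isomorphism on bounded cohomology. By the translation principle, $\Hl_*(f)$ is an isomorphism. The composition $H_i(X;\R)\to\Hl_i(X)\to\Hl_i(BG)$ factors through $H_i(BG;\R)=0$. This proves the first part.

With coefficients, the translation principle gives $\Hl_*(\Gamma;V)\cong\Hl_*(G;V_A)$, where $V_A$ denotes the Banach coinvariants~\cite[Section~5.2]{loeh}. Since $H_i(G;V_A)=0$, the same argument applies.
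\end{proof}

\section{Resolutions of bounded propagation}\label{sec:res}

\noindent
In this section, we turn a finite free complex with finite-dimensional homology into a resolution with uniformly supported differentials. Throughout, $G$ is a finitely generated group. Tensor products are taken over~$\R$, carry the diagonal action, and obey the Koszul sign rule.

\begin{defi}[Bounded propagation]
A free $\R G$-resolution $(P,\partial)$ of~$\R$ has \emph{bounded propagation} if there are a graded linear subspace $P^0\subset P$ and a finite set $S\subset G$ such that
\[ P=\bigoplus_{g\in G}gP^0\qquad\text{and}\qquad\partial P^0\subset\sum_{g\in S}gP^0. \]
\end{defi}

The space~$P^0$ may be infinite-dimensional in each degree. What matters is that $S$ does not depend on the degree.

\begin{thm}\label{thm:res}
Let $C$ be a complex of finitely generated free $\R G$-modules, concentrated in degrees $0,\dots,n$. Suppose that $H_0(C)$ is the trivial module~$\R$ and that $H_*(C)$ is finite-dimensional. Then $\R$ has a free $\R G$-resolution of bounded propagation.
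\end{thm}

We first build a resolution from~$C$ by iterated mapping cones, and then conjugate its differential. Let $C^0\subset C$ be the real span of a homogeneous $\R G$-basis. This space is finite-dimensional, and $C=\bigoplus_g gC^0$.

\subsection{An iterated mapping cone}

Let $\varepsilon\colon C\to\R$ be the augmentation, extended by zero in positive degrees. Let $K$ be its kernel, and let $L=\Sigma K$ be the suspension, with elements~$sk$ and differential $\partial(sk)=-s\,\partial k$. Set
\[ T=\bigoplus_{j\ge0}L^{\otimes j},\qquad P=T\otimes C,\qquad P^0=T\otimes C^0. \]
Then $gP^0=T\otimes gC^0$, so $P=\bigoplus_g gP^0$ is free. We write $\partial$ for the tensor product differential on~$P$.

For $r\ge1$, consider the complex of equivariant maps
\[ \A_r=\Hom_{\R G}(L^{\otimes r}\otimes C,\,C),\qquad\delta f=\partial f-(-1)^{|f|}f\partial. \]
For $f\in\A_r$ and $f'\in\A_{r'}$, put $f\cdot f'=f\circ(\id_{L^{\otimes r}}\otimes f')\in\A_{r+r'}$. This makes $\A=\bigoplus_{r\ge1}\A_r$ a differential graded algebra without unit.

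Each $f\in\A_r$ defines an endomorphism~$\widehat f$ of~$P$. On $L^{\otimes j}\otimes C$ it is $\id_{L^{\otimes(j-r)}}\otimes f$ if $j\ge r$, and zero if $j<r$. The assignment $f\mapsto\widehat f$ is injective and multiplicative on~$\A$, and it takes $\delta$ to the graded commutator with~$\partial$. Thus, for $\mu\in\A$ of degree~$-1$, the operator $\partial+\widehat\mu$ has square zero if and only if
\begin{equation}\label{eq:mc}
\delta\mu+\mu\cdot\mu=0.
\end{equation}
The complex $L^{\otimes r}\otimes C$ is concentrated in degrees at least~$r$. Consequently,
\begin{equation}\label{eq:arity}
\text{$\A_r$ is zero in degrees $0$ and $-1$ whenever $r>n+1$.}
\end{equation}

\begin{lem}\label{lem:cone}
Define $\mu\in\A_1$ by $\mu(sk\otimes c)=\varepsilon(c)\,k$. Then $(P,\partial+\widehat\mu)$ is a free resolution of~$\R$.
\end{lem}

\begin{proof}
We have $\delta\mu=0$ because $\varepsilon$ is a chain map, and $\mu\cdot\mu=0$ because $\varepsilon(K)=0$. So \eqref{eq:mc} holds. Extend $\varepsilon$ to~$P$ by zero on the summands with $j\ge1$. This is a surjective chain map; let $\overline P$ be its kernel.

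The decomposition $P=C\oplus(L\otimes P)$ identifies $P$ with the mapping cone of the chain map $K\otimes P\to C$, $k\otimes p\mapsto\varepsilon(p)k$. Accordingly, $\overline P$ is the mapping cone of $\id\otimes\varepsilon\colon K\otimes P\to K$. This map is surjective with kernel $K\otimes\overline P$, and hence
\[ H_i(\overline P)\cong H_{i-1}(K\otimes\overline P). \]
Both $K$ and $\overline P$ vanish in negative degrees. The K\"unneth formula and induction on~$i$ now give $H_i(\overline P)=0$ for all~$i$.
\end{proof}

\subsection{Controlled maps}

The operator in Lemma~\ref{lem:cone} need not have bounded propagation, because $k$ can lie far from~$c$. Finite-dimensionality of the homology lets us correct this.

\begin{defi}[Controlled maps]
A map $f\in\A_r$ is \emph{controlled} if $f(L^{\otimes r}\otimes C^0)$ is finite-dimensional. The controlled maps form a subspace $\A_r^c\subset\A_r$.
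\end{defi}

By equivariance, a controlled map sends $L^{\otimes r}\otimes E$ into a finite-dimensional space for every finite-dimensional $E\subset C$. Controlled maps are therefore closed under~$\delta$ and under products.

\begin{lem}\label{lem:control}
The quotient complex $\A_r/\A_r^c$ is acyclic.
\end{lem}

\begin{proof}
Filter the factor~$C$ in the source by its skeleta. This induces a finite filtration of~$\A_r/\A_r^c$. An equivariant map $L^{\otimes r}\otimes\R G\to C$ is the same as an arbitrary linear map $L^{\otimes r}\otimes1\to C$. So each graded piece is a finite direct sum of shifts of
\[ \Hom_\R(L^{\otimes r},C)\big/\{\text{maps of finite rank}\}. \]
Since $H_*(C)$ is finite-dimensional, there are $\R$-linear maps $\eta,\pi\colon C\to C$ with $\partial\eta+\eta\partial=\id-\pi$ and $\pi$ of finite rank. Postcomposition with~$\eta$ contracts the displayed complex.
\end{proof}

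\begin{proof}[Proof (of Theorem~\ref{thm:res})]
Let $\mu=\sum_r\mu_r$ have degree~$-1$, with $\mu_r\in\A_r$, and suppose that $(P,\partial+\widehat\mu)$ is a resolution of~$\R$. Lemma~\ref{lem:cone} provides such an element.

Assume that $\mu_1,\dots,\mu_{r-1}$ are controlled. By~\eqref{eq:mc},
\[ \delta\mu_r=-\sum_{i=1}^{r-1}\mu_i\cdot\mu_{r-i} \]
is controlled. By Lemma~\ref{lem:control}, there is $h\in\A_r$ of degree~$0$ such that $\mu_r+\delta h$ is controlled. The element~$h$ is nilpotent by~\eqref{eq:arity}, and
\[ (1+\widehat h)^{-1}(\partial+\widehat\mu)(1+\widehat h)=\partial+\widehat{\mu'},
\qquad\mu'=(1+h)^{-1}\cdot\bigl(\delta h+\mu+\mu\cdot h\bigr). \]
The new complex is isomorphic to the old one, so it is again a resolution of~$\R$. Moreover, $\mu'_i=\mu_i$ for $i<r$, and $\mu'_r=\mu_r+\delta h$.

After $n+1$ such steps, $\mu_1,\dots,\mu_{n+1}$ are controlled. All further components vanish by~\eqref{eq:arity}. The space
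\[ E=C^0+\partial C^0+\sum_{r=1}^{n+1}\mu_r(L^{\otimes r}\otimes C^0) \]
is finite-dimensional, so it lies in $\sum_{g\in S}gC^0$ for some finite~$S$. We conclude that $(\partial+\widehat\mu)P^0\subset T\otimes E\subset\sum_{g\in S}gP^0$.
\end{proof}

\section{Collapsing long paths}\label{sec:paths}

\noindent
We now show that simplices spanned by long paths in a Cayley graph do not contribute to real homology. Let $S=S^{-1}$ be a finite generating set of~$G$ containing~$1$, and let $d$ be the left-invariant word metric. Let $C_*(G)$ be the homogeneous bar resolution, so that $C_k(G)$ has real basis~$G^{k+1}$.

\begin{defi}[Paths]
An \emph{$m$-path} is a tuple $(g_0,\dots,g_m)$ with $d(g_{i-1},g_i)\le1$ for all~$i$. We write $C^{(m)}_*(G)\subset C_*(G)$ for the subcomplex spanned by all non-empty subtuples of $m$-paths.
\end{defi}

Entries may be repeated, so this subcomplex contains all $k$-paths with $k\le m$.

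\begin{thm}[Collapse of paths]\label{thm:collapse}
For all sufficiently large~$m$, there is a $G$-equivariant, augmentation-preserving chain map $\psi\colon C^{(m)}_*(G)\to C_*(G)$ that is zero in degree~$m$.
\end{thm}

We cover each simplex by convex sets that depend on a function $G\to[0,m]$ (Section~\ref{ss:covers}). For a random function, the nerve of a given cover very probably has dimension less than~$m$ (Section~\ref{ss:ties}). The local lemma achieves this for all simplices at once (Section~\ref{ss:lll}). Averaging the maps to the nerves then gives~$\psi$.

\subsection{Convex covers}\label{ss:covers}

Let $G$ act on $\Omega=[0,m]^G$ by $(g\omega)(h)=\omega(g^{-1}h)$. Let $D=S^{3m}$ be the ball of radius~$3m$. For $\omega\in\Omega$, a subtuple $\tau=(g_0,\dots,g_k)$ of an $m$-path, and $h\in G$, consider the affine function
\[ f_h(t)=\omega(h)-\sum_{i=0}^kt_i\,d(g_i,h) \]
on the standard simplex~$\Delta^k$. We have $f_{g_0}\ge-m$, whereas $f_h<-m$ for $h\notin g_0D$. So $\max_hf_h(t)$ exists and lies in~$[-m,m]$. The elements attaining it are the \emph{winners at~$t$}; they all lie in~$g_0D$.

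\begin{defi}[Nerve of winners]
Let $N_\omega(\tau)$ be the simplicial complex whose simplices are the non-empty subsets of~$G$ consisting of winners at a common point of~$\Delta^k$.
\end{defi}

The set of points at which a given element wins is compact and convex. Hence $N_\omega(\tau)$ is the nerve of a finite cover of~$\Delta^k$ by compact convex sets, and it is contractible by the nerve theorem~\cite[Section~10]{bjoerner}. The definition also gives
\[ N_{g\omega}(g\tau)=gN_\omega(\tau),\qquad N_\omega(\tau')\subset N_\omega(\tau) \]
for $g\in G$ and subtuples $\tau'$ of~$\tau$. For fixed~$J$, the condition $J\in N_\omega(\tau)$ is closed in~$\omega$ and depends only on~$\omega|_{g_0D}$. In particular,
\[ B=\bigl\{\omega\bigm|\text{$\dim N_\omega(\sigma)\ge m$ for some $m$-path $\sigma$ starting at $1$}\bigr\} \]
is a closed set that depends only on the coordinates in~$D$.

\subsection{The probability of a large tie}\label{ss:ties}

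Put $s=\max(|S|,2)$ and $\lambda=10\log s$. Let $\nu$ be the law of $\min(E,m)$, where $E$ is exponentially distributed with rate~$\lambda$.

\begin{lem}\label{lem:ties}
The product measure $\nu^G$ satisfies
\[ \nu^G(B)\le s^{-7m}+s^m\cdot\frac{2m\,\lambda^{m+1}(m+1)^{(m+1)/2}}{m!}. \]
In particular, $|D|^2\,\nu^G(B)\to0$ as $m\to\infty$.
\end{lem}

\begin{proof}
Write $\omega(h)=\min(E_h,m)$ with independent exponential variables~$E_h$. The probability that $E_h>m$ for some $h\in D$ is at most $s^{3m}e^{-\lambda m}=s^{-7m}$. Outside this event, $\omega(h)=E_h$ for all $h\in D$.

Fix one of the at most $s^m$ paths $\sigma=(g_0,\dots,g_m)$ with $g_0=1$. In the coordinates $x_j=t_j+\dots+t_m$, the simplex~$\Delta^m$ becomes
\[ \Delta=\{x\in\R^m\mid1\ge x_1\ge\dots\ge x_m\ge0\}, \]
which has volume~$1/m!$. For $u\in\R$ put
\[ y_h(u,x)=u+\sum_{i=0}^mt_i\,d(g_i,h)
=u+d(g_0,h)+\sum_{j=1}^mx_j\bigl(d(g_j,h)-d(g_{j-1},h)\bigr). \]
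Suppose that $\omega|_D=E|_D$ and $\dim N_\omega(\sigma)\ge m$. Then, for some $J\subset D$ with $|J|=m+1$, the following event~$B_J$ occurs: there is $(u,x)\in[-m,m]\times\Delta$ such that
\[ E_h=y_h(u,x)\quad(h\in J),\qquad E_h\le y_h(u,x)\quad(h\in D\setminus J). \]

Consider the affine self-map $(u,x)\mapsto(y_h(u,x))_{h\in J}$ of~$\R^{m+1}$. Because $\sigma$ is a path, the entries of its linear part lie in~$[-1,1]$. By Hadamard's inequality, its determinant has absolute value at most $H=(m+1)^{(m+1)/2}$.

If the determinant is zero, then $B_J$ has probability zero. Otherwise, $(E_h)_{h\in J}$ determines~$(u,x)$. Let $p(y)=\min(1,e^{-\lambda y})$ be the probability that $E>y$; the density of~$E$ is at most~$\lambda p$. Conditioning on $(E_h)_{h\in J}$ and changing variables gives
\[ \Pr(B_J)\le H\lambda^{m+1}\int_{[-m,m]\times\Delta}\ \prod_{h\in J}p(y_h)\prod_{h\in D\setminus J}\bigl(1-p(y_h)\bigr)\,du\,dx. \]
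Summed over all subsets $J\subset D$, these integrands add up to~$1$. Hence $\sum_J\Pr(B_J)\le H\lambda^{m+1}\cdot2m/m!$, which proves the estimate.

Finally, $|D|^2\le s^{6m}$. By Stirling's formula, the second term of the estimate is at most $c^mm^{-m/2}$, with $c$ depending only on~$s$. This gives the last assertion.
\end{proof}

\subsection{An invariant local lemma}\label{ss:lll}

We need the local lemma in a form that yields an invariant measure. Versions of this kind are known~\cite{bernshteyn}. We include the proof, which is the argument of Moser and Tardos~\cite{mt}.

\begin{lem}\label{lem:lll}
If $e\,|D|^2\,\nu^G(B)<1$, then there is a $G$-invariant Borel probability measure~$\rho$ on~$\Omega$ with $\rho(B)=0$.
\end{lem}

\begin{proof}
Put $b=|D|^2$ and $p=\nu^G(B)$. Call $g$ \emph{violated} by~$\omega$ if $g^{-1}\omega\in B$; this depends only on~$\omega|_{gD}$. Say that $g$ and~$g'$ \emph{overlap} if $gD\cap g'D\ne\emptyset$. Each element overlaps at most $b$ elements, including itself.

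Take a table $(\omega^j_h)_{h\in G,\,j\ge0}$ of independent variables with law~$\nu$, and start from the configuration~$(\omega^0_h)_h$. In each round, give all elements of~$G$ fresh independent priorities, uniform in~$[0,1]$. \emph{Select} each violated element whose priority exceeds that of all other violated elements overlapping it. The sets~$gD$ of the selected elements are disjoint. At every $h$ in one of these sets, pass to the next entry of the table.

To a selection of~$g$ in round~$i$ we assign a labelled rooted tree. Begin with a root labelled~$g$, and go through the rounds $i-1,\dots,1$. Whenever an element~$g'$ selected in the current round overlaps the label of an existing vertex, attach a vertex labelled~$g'$ to a deepest such vertex. The resulting tree is finite.

Of two distinct vertices with overlapping labels, the one from the earlier round is strictly deeper. In particular, siblings have distinct labels. So at most $\binom{bk}{k}\le(eb)^k$ such trees have $k$ vertices and root label~$g$.

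Let $v$ be a vertex with label~$g'$, and let $h\in g'D$. The selections that changed the value at~$h$ before the round of~$v$ correspond exactly to the deeper vertices whose label~$g''$ satisfies $h\in g''D$. Thus the tree determines the table entries on which each of its vertices was violated. Distinct vertices use disjoint sets of entries. A given tree with $k$ vertices therefore occurs with probability at most~$p^k$.

Different selections of~$g$ give different trees, as the numbers of vertices labelled~$g$ differ. Hence the expected number of selections of~$g$ is at most $\sum_{k\ge1}(ebp)^k<\infty$. It follows that almost surely every coordinate changes only finitely often, so that there is a limit configuration.

An element violated by the limit is violated in all but finitely many rounds. In each such round it is selected with conditional probability at least~$1/b$, so it would almost surely be selected infinitely often. Thus the limit almost surely violates no element. Its law~$\rho$ is invariant because the procedure is equivariant.
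\end{proof}

\subsection{Averaging}

\begin{proof}[Proof (of Theorem~\ref{thm:collapse})]
By Lemma~\ref{lem:ties}, Lemma~\ref{lem:lll} applies for all large~$m$. Let $\rho$ be the resulting measure. By invariance, for $\rho$-almost every~$\omega$ we have $\dim N_\omega(\sigma)<m$ for all $m$-paths~$\sigma$.

Let $O_*$ denote real oriented simplicial chains, with their standard Euclidean norm. Let $O_*(G)$ be the chain complex of the full simplex on the set~$G$. For $\omega\in\Omega$, we define a chain map $\psi_\omega\colon C^{(m)}_*(G)\to O_*(G)$ by induction on the degree. For $\tau=(g_0,\dots,g_k)$, let $\psi_\omega(\tau)$ be the chain of least norm in $O_k(N_\omega(\tau))$ with boundary~$\psi_\omega(\partial\tau)$. For $k=0$ we prescribe augmentation~$1$ instead.

Such a chain exists because $\psi_\omega(\partial\tau)$ is a reduced cycle in the contractible complex~$N_\omega(\tau)$. It is unique, and therefore $\psi_{g\omega}(g\tau)=g\psi_\omega(\tau)$. It depends only on the complexes~$N_\omega(\tau')$ for the subtuples~$\tau'$ of~$\tau$. Hence $\omega\mapsto\psi_\omega(\tau)$ is a Borel function with finitely many values, and
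\[ \tau\longmapsto\int_\Omega\psi_\omega(\tau)\,d\rho(\omega) \]
defines an augmentation-preserving chain map to~$O_*(G)$. It is equivariant because $\rho$ is invariant. It is zero in degree~$m$ because $O_m(N_\omega(\sigma))=0$ almost surely.

We obtain $\psi$ by composing with the equivariant chain map $O_*(G)\to C_*(G)$ that sends $[h_0,\dots,h_k]$ to $\frac1{(k+1)!}\sum_\pi\sgn(\pi)\,(h_{\pi(0)},\dots,h_{\pi(k)})$.
\end{proof}

\section{The dimension principle}\label{sec:dim}

\noindent
The two preceding sections show that the dimension is finite. A standard spectral sequence argument then determines its value.

\subsection{Finiteness of the dimension}

\begin{prop}\label{prop:finite}
Let $G$ be finitely generated. If $\R$ has a free $\R G$-resolution of bounded propagation, then $\cd_\R G<\infty$.
\end{prop}

\begin{proof}
Let $(P,\partial)$ be such a resolution, with augmentation~$\varepsilon$, subspace~$P^0$, and finite set~$S$. Enlarge $S$ to a symmetric generating set containing~$1$. For $g\in G$, let $c_g$ be the operator on~$C_*(G)$ that puts $g$ in front of a tuple. Define $\varphi\colon P\to C_*(G)$ on $v\in gP^0_k$ by
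\[ \varphi_0(v)=\varepsilon(v)\cdot(g),\qquad\varphi_k(v)=c_g\,\varphi_{k-1}(\partial v)\quad(k\ge1). \]
This is an equivariant chain map, since $\partial c_gz=z$ for every reduced cycle~$z$. By induction, $\varphi_k(gP^0_k)$ lies in the span of the $k$-paths starting at~$g$.

Choose $m$ and $\psi$ as in Theorem~\ref{thm:collapse}. The composition $\psi\varphi$ is defined in degrees at most~$m$ and vanishes in degree~$m$. Extended by zero, it is a chain map $P\to C_*(G)$ between free resolutions that lifts~$\id_\R$. It is therefore a homotopy equivalence. The isomorphism that it induces on $H^k(G;V)$ is zero for all $k\ge m$ and all $\R G$-modules~$V$. Hence $\cd_\R G<m$.
\end{proof}

\subsection{The dimension formula -- proof of Theorem~\ref{thm:dim}}

\begin{thm}[Dimension principle, algebraic form]\label{thm:alg}
Let $G$ and $C$ be as in Theorem~\ref{thm:res}, and let $q$ be maximal with $H_q(C)\ne0$. Then $\cd_\Q G$ is finite, and
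\[ \cd_\Q G+q=\max\bigl\{i\bigm|\text{$H^i(\Hom_{\R G}(C,V))\ne0$ for some $\R G$-module $V$}\bigr\}. \]
\end{thm}

\begin{proof}
By Theorem~\ref{thm:res} and Proposition~\ref{prop:finite}, the number $c=\cd_\R G=\cd_\Q G$ is finite. Consider the spectral sequence
\[ E_2^{ij}=\Ext^i_{\R G}\bigl(H_j(C),V\bigr)=H^i\bigl(G;H_j(C)^*\otimes V\bigr)
\Longrightarrow H^{i+j}\bigl(\Hom_{\R G}(C,V)\bigr). \]
It is concentrated in the rectangle $0\le i\le c$, $0\le j\le q$. So the abutment vanishes above degree~$c+q$, and equals $E_2^{cq}$ in that degree.

Choose $V_0$ with $H^c(G;V_0)\ne0$. Put $W=H_q(C)$ and $V=W\otimes V_0$. As $0<\dim W<\infty$, the normalised trace splits off the trivial module from $W^*\otimes W$. Hence $H^c(G;V_0)$ is a direct summand of~$E_2^{cq}$, and so $E_2^{cq}\neq0$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:dim})]
The group~$G$ is a quotient of~$\pi_1(X)$, so it is finitely generated. Apply Theorem~\ref{thm:alg} to the real cellular chain complex~$C$ of~$\widehat X$. The complex $\Hom_{\R G}(C,V)$ computes the cohomology of~$X$ with local coefficients in~$V$, which vanishes above~$\dim X$.

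A closed $n$-manifold is homotopy equivalent to a finite complex~\cite{ks}, and its cohomology with local coefficients vanishes above degree~$n$. If it is oriented, then its real cohomology in degree~$n$ is non-zero. This gives the equality.
\end{proof}

\begin{caveat}
The hypothesis on $H_*(\widehat X;\R)$ cannot be dropped, because every finitely generated group is the deck group of a covering of a finite graph. Characteristic zero is needed as well: $\Z/p$ acts freely on a circle and has infinite cohomological dimension over~$\mathbb F_p$. Nor can one replace $\cd_\Q$ by the virtual cohomological dimension, as examples of Farrell and Stark show~\cite{fs}.
\end{caveat}

\section{Applications}\label{sec:app}

\noindent
We first return to $\ell^1$-homology and prove the vanishing theorem. We then derive the statements of Corollary~\ref{cor:intro}.

\subsection{Simplicial volume -- proof of Theorem~\ref{thm:van}}

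The following criterion does not require asphericity.

\begin{cor}\label{cor:cover}
Let $M$ be an oriented, closed, connected $n$-manifold. Let $\widehat M\to M$ be a connected regular covering such that $\pi_1(\widehat M)$ is amenable and $H_*(\widehat M;\R)$ is finite-dimensional, with top non-zero degree~$q$. Then $H_i(M;\R)\to\Hl_i(M)$ is zero for all $i>n-q$. In particular, $M$ is $\ell^1$-invisible if $q\ge1$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:dim}, the deck group has real cohomological dimension~$n-q$. Apply Proposition~\ref{prop:reduction} to a finite complex homotopy equivalent to~$M$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:van})]
The group $\Gamma=\pi_1(M)$ is torsion-free and has cohomological dimension $n=\dim M$.

\emph{Ad~3.} The covering of~$M$ associated with~$A$ is a classifying space for~$A$. So Corollary~\ref{cor:cover} applies with $q\ge1$.

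\emph{Ad~2.} An infinite amenable group with a finite classifying space has Euler characteristic zero~\cite{cg}. Hence $1<\dim H_*(A;\R)<\infty$, and we are in the third case.

\emph{Ad~1.} The Hirsch length of an elementary amenable group is bounded by its cohomological dimension~\cite{hillman}. Torsion-free elementary amenable groups of finite Hirsch length are virtually solvable~\cite{hl}. Thus the largest solvable normal subgroup of~$A$ has finite index in~$A$, and so is non-trivial. Let $A_0$ be the last non-trivial term of its derived series. Then $A_0$ is characteristic in~$A$, and hence normal in~$\Gamma$.

The group~$A_0$ is torsion-free Abelian of some rank~$k$ with $1\le k\le n$. Therefore $H_*(A_0;\R)\cong\Lambda^*(A_0\otimes_\Z\R)$ has dimension~$2^k$~\cite[Section~V.6]{brown}. The third case applies to~$A_0$.
\end{proof}

Vanishing of the class itself, and not only of its semi-norm, gives more:

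\begin{cor}
Let $M$ be an $n$-manifold as in Theorem~\ref{thm:van}, with fundamental group~$\Gamma$.
\begin{enumerate}
\item The map $H_n(\Gamma;V)\to\Hl_n(\Gamma;V)$ is zero for every Banach $\Gamma$-module~$V$.
\item If $M$ is the boundary of an oriented compact manifold~$W$, then the interior of~$W$ has finite simplicial volume.
\end{enumerate}
\end{cor}

\begin{proof}
The proof above provides an amenable normal subgroup whose quotient has real cohomological dimension less than~$n$. So the first part follows from Proposition~\ref{prop:reduction}. The second follows from L\"oh's finiteness criterion~\cite[Section~6.2]{loeh}, by which the interior of~$W$ has finite simplicial volume exactly when $\partial W$ is $\ell^1$-invisible.
\end{proof}

\begin{caveat}\label{cav:amenable}
Theorem~\ref{thm:van} leaves L\"uck's question open when every non-trivial amenable normal subgroup of~$\pi_1(M)$ is either $\R$-acyclic or has infinite-dimensional real homology. For an acyclic subgroup, the quotient has the same dimension as~$M$. For infinite-dimensional homology, the proof of Lemma~\ref{lem:control} does not apply.
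\end{caveat}

\subsection{Quotients and centres}

A group~$\Gamma$ is of type~$FP$ if $\Z$ has a resolution of finite length by finitely generated projective $\Z\Gamma$-modules. Fundamental groups of closed aspherical manifolds are of this type.

\begin{cor}\label{cor:quot}
Let $\Gamma$ be of type~$FP$, and let $N$ be a normal subgroup such that $H_*(N;\R)$ is finite-dimensional (e.g., $N$ of type~$FP$). Then $\cd_\Q(\Gamma/N)<\infty$.
\end{cor}

\begin{proof}
Tensor a finite projective resolution for~$\Gamma$ with the two-term free resolution for the infinite cyclic group. This gives a finite projective resolution for $\Gamma\times\Z$ whose alternating sum in~$K_0$ is zero. Hence $\Gamma\times\Z$ has a resolution~$F$ of finite length by finitely generated free modules~\cite[Section~VIII.6]{brown}.

Put $G=(\Gamma/N)\times\Z$. The complex $C=\R\otimes_{\Z N}F$ consists of finitely generated free $\R G$-modules, and its homology is~$H_*(N;\R)$. By Theorem~\ref{thm:alg}, we have $\cd_\Q(\Gamma/N)\le\cd_\Q G<\infty$.
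\end{proof}

\begin{cor}\label{cor:centre}
The centre of a group of type~$FP$ is finitely generated.
\end{cor}

\begin{proof}
Let $Z$ be the centre of a group~$\Gamma$ of type~$FP$. Since $\Gamma$ has finite cohomological dimension, $Z$ is torsion-free of finite rank. Choose a finitely generated subgroup $Z_0\subset Z$ such that $Z/Z_0$ is a torsion group, and put $G=\Gamma/Z_0$. By Corollary~\ref{cor:quot}, the number $c=\cd_\Q G$ is finite. Moreover, $G$ is of type~$FP_\infty$ over~$\Z$, because $\Gamma$ and $Z_0$ are~\cite[Proposition~2.7]{bieri}.

Kropholler showed that these two properties bound the orders of the finite subgroups of~$G$~\cite{kropholler}. We recall the argument. Take a resolution~$F$ of~$\Z$ by finitely generated free $\Z G$-modules. Let $U$ be the image of $F_{c+1}\to F_c$, and let $\theta\in H^{c+1}(G;U)$ be the class of $F_{c+1}\to U$. We have
\[ H^{c+1}(G;U)\otimes_\Z\Q\cong H^{c+1}(G;U\otimes_\Z\Q)=0, \]
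so $k\theta=0$ for some integer $k\ge1$. Every class in $H^{c+1}(G;V)$ is the image of~$\theta$ under a module map $U\to V$, and hence is killed by~$k$. By Shapiro's lemma, $k$ also kills $H^{c+1}(H;V)$ for all subgroups $H\subset G$ and all $\Z H$-modules~$V$. If $H$ is finite, dimension shifting gives a module~$V$ with $H^{c+1}(H;V)\cong\Z/|H|$. Thus $|H|$ divides~$k$.

The group $Z/Z_0\subset G$ is locally finite, so it has at most $k$ elements. Therefore $Z$ is finitely generated.
\end{proof}

\begin{cor}\label{cor:sphere}
If a discrete group~$G$ acts freely, properly, and cocompactly on $S^k\times\R^l$ with $k\ge1$, then $\cd_\Q G\le l$.
\end{cor}

\begin{proof}
The quotient is a closed manifold of dimension~$k+l$. As in the proof of Theorem~\ref{thm:dim}, we can apply Theorem~\ref{thm:alg}, here with $q=k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bernshteyn} A.~Bernshteyn. Measurable versions of the Lov\'asz Local Lemma. \emph{Adv. Math.} 353, 2019.

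\bibitem{bieri} R.~Bieri. \emph{Homological Dimension of Discrete Groups}. Second edition, Queen Mary College Mathematics Notes, 1981.

\bibitem{bjoerner} A.~Bj\"orner. Topological methods. In \emph{Handbook of Combinatorics}, Elsevier, 1995.

\bibitem{brown} K.~S.~Brown. \emph{Cohomology of Groups}. Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{bcl} M.~Bucher, C.~Connell, J.-F.~Lafont. Vanishing simplicial volume for certain affine manifolds. \emph{Proc. Amer. Math. Soc.} 146, 2018.

\bibitem{cwy} S.~Cappell, S.~Weinberger, M.~Yan. Closed aspherical manifolds with center. \emph{J. Topol.} 6, 2013.

\bibitem{cg} J.~Cheeger, M.~Gromov. $L_2$-cohomology and group cohomology. \emph{Topology} 25, 1986.

\bibitem{fs} F.~T.~Farrell, C.~W.~Stark. Cocompact spherical-Euclidean spaceform groups of infinite VCD. \emph{Bull. London Math. Soc.} 25, 1993.

\bibitem{vbc} M.~Gromov. Volume and bounded cohomology. \emph{Publ. Math. IH\'ES} 56, 1982.

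\bibitem{filling} M.~Gromov. Filling Riemannian manifolds. \emph{J. Differential Geom.} 18, 1983.

\bibitem{guth} L.~Guth. Volumes of balls in large Riemannian manifolds. \emph{Ann. of Math.} 173, 2011.

\bibitem{hillman} J.~A.~Hillman. Elementary amenable groups and $4$-manifolds with Euler characteristic~$0$. \emph{J. Austral. Math. Soc. Ser.~A} 50, 1991.

\bibitem{hl} J.~A.~Hillman, P.~A.~Linnell. Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable. \emph{J. Austral. Math. Soc. Ser.~A} 52, 1992.

\bibitem{ivanov} N.~V.~Ivanov. Foundations of the theory of bounded cohomology. \emph{J. Soviet Math.} 37, 1987.

\bibitem{ks} R.~C.~Kirby, L.~C.~Siebenmann. On the triangulation of manifolds and the Hauptvermutung. \emph{Bull. Amer. Math. Soc.} 75, 1969.

\bibitem{kropholler} P.~H.~Kropholler. On groups of type $(FP)_\infty$. \emph{J. Pure Appl. Algebra} 90, 1993.

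\bibitem{lr} K.~B.~Lee, F.~Raymond. \emph{Seifert Fiberings}. Mathematical Surveys and Monographs 166, AMS, 2010.

\bibitem{loeh} C.~L\"oh. Isomorphisms in $\ell^1$-homology. \emph{M\"unster J. Math.} 1, 2008.

\bibitem{lueck} W.~L\"uck. \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}. Springer, 2002.

\bibitem{mpx} G.~L.~Miller, R.~Peng, S.~C.~Xu. Parallel graph decompositions using random shifts. \emph{Proceedings of SPAA}, 2013.

\bibitem{mt} R.~A.~Moser, G.~Tardos. A constructive proof of the general Lov\'asz Local Lemma. \emph{J. ACM} 57, 2010.

\bibitem{openai} OpenAI. Preprint on the Bass trace conjecture, 2026. Cited from memory, for attribution only.

\bibitem{papasoglu} P.~Papasoglu. Uryson width and volume. \emph{Geom. Funct. Anal.} 30, 2020.

\bibitem{yano} K.~Yano. Gromov invariant and $S^1$-actions. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 29, 1982.

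\end{thebibliography}

\end{document}
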